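\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\w}{\omega}
\newcommand{\IR}{\mathbb R}
\newcommand{\IP}{\mathbb P}
\newcommand{\IU}{\mathbb U}
\newcommand{\PP}{\mathcal P}
\newcommand{\cbox}{\boxdot}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ext}{\sqsupseteq}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bb}{\mathfrak b}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cc}{\mathfrak c}

\title[The box-product of countably many real lines]{The box-product of countably many real lines need not be normal}
\author{Claude}
\date{Autonomous unpublished manuscript}

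\begin{document}

\begin{abstract}
We prove that it is consistent with ZFC that the box-product of countably many Cantor sets, and hence that of countably many real lines, is not normal. By a theorem of M.\,E.~Rudin, these spaces are paracompact under the Continuum Hypothesis. So the problem of Tietze and Stone on the normality of $\square^\w\IR$ is independent of ZFC. The proof realizes a uniform space of subsets of $\w_1\times\w_2$ inside the box-product, taken modulo finite changes, by means of a ccc forcing. In the resulting model the continuum can have the smallest possible value $\w_3$. We also apply the result to quotients of box-products of groups by uniform direct limits.
\end{abstract}
\maketitle

\section{Introduction}

The {\em box-product} $\square_{n\in\w}X_n$ of topological spaces is their Cartesian product with the topology generated by all products of open sets. If the spaces are pointed, then the points with finitely many non-distinguished coordinates form the {\em small box-product} $\cbox_{n\in\w}X_n$. When all factors equal $X$, we write $\square^\w X$ and $\cbox^\w X$.

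Banakh and Repov\v s \cite[5.5]{BR} showed that the small box-product of uniform spaces is homeomorphic to the direct limit of the finite products in the category of uniform spaces. In particular, $\cbox^\w\IR$ is the LF-space $\IR^\infty$. The two products also appear together: the pair $(\square^\w l_2,\cbox^\w l_2)$ is the local model for diffeomorphism groups of non-compact manifolds with the Whitney topology \cite{BMSY}. Small box-products of metrizable spaces are paracompact \cite[2.2]{BMSY}. For the ambient box-product, already the following question, attributed to Tietze and to A.\,H.~Stone, has been a long-standing open problem:
\begin{center}
{\em Is the space $\square^\w\IR$ normal?}
\end{center}
Its history is described in the surveys \cite{vD2}, \cite{Wi}, \cite{RW}.

Rudin \cite{Ru} proved that $\square^\w\IR$ is paracompact under the Continuum Hypothesis. Kunen \cite{Ku} reduced the paracompactness of a countable box-product of compacta to that of its quotient modulo finite changes. A box-product of countably many compact metrizable spaces is paracompact if $\bb=\dd$ (see \cite{vD2}), if $\dd=\cc$ \cite{Ro1}, and after the usual finite support iterations of uncountable cofinality \cite{Ro2}. Here $\bb$ and $\dd$ are the least sizes of an unbounded and of a cofinal subset of $(\w^\w,\le^*)$, and $\cc=2^\w$.

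The known negative results require larger factors or more of them. Van Douwen \cite{vD1} found a non-normal countable box-product of metrizable spaces, one of which is the space of irrationals. Lawrence \cite{La} proved that the box-product of uncountably many real lines is not normal. To our knowledge, no model was known in which a box-product of countably many compact metrizable spaces fails to be normal, or even paracompact. Our main result provides such a model.

\begin{theorem}\label{main}
Let $\kappa<\lambda$ be uncountable regular cardinals and $\mu=2^\lambda$. There is a ccc forcing extension in which $\bb=\kappa$, $\dd=\lambda$, $\cc=\mu$, and the box-product of countably many Cantor sets is not normal.
\end{theorem}

\begin{corollary}\label{cantor}
It is consistent with $\cc=\w_3$ that the box-product of any infinite family of Hausdorff spaces, each containing a copy of the Cantor set, is not normal.
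\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} with $\kappa=\w_1$ and $\lambda=\w_2$ to a model of GCH. Every such box-product contains a closed copy of the box-product of countably many Cantor sets.
\end{proof}

Together with Rudin's theorem this answers the question of Tietze and Stone.

\begin{corollary}\label{independent}
If ZFC is consistent, then the normality of $\square^\w\IR$ is independent of ZFC, and so is its paracompactness. The same holds for $\square^\w[0,1]$.
\end{corollary}

By the positive results quoted above, non-normality of the box-product of Cantor sets implies $\bb<\dd<\cc$. So the value $\w_3$ in Corollary~\ref{cantor} cannot be lowered. We do not settle the corresponding question for the convergent sequence $\w+1$; see Remark~\ref{sequence}.

Theorem~\ref{main} will be deduced from two theorems about an auxiliary uniform space. Fix uncountable regular cardinals $\kappa<\lambda$ and consider the set
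$$Q=\kappa\times\lambda$$
with the coordinatewise order. For $d\in Q$ put $\up d=\{c\in Q:c\ge d\}$ and $\dn d=\{c\in Q:c\le d\}$. The poset $Q$ is well-founded, its antichains are finite, and its subsets of size $<\kappa$ are bounded. The entourages $\{(A,B):A\sd B\subset\up d\}$, $d\in Q$, generate a uniformity on the power set $\PP(Q)$.

The first theorem, proved in ZFC, gives a closed discrete subset of $\PP(Q)$ which is split into two parts that are hard to keep apart.

\begin{theorem}\label{chains}
There are disjoint families $X,Y\subset\PP(Q)$ with the following properties.
\begin{enumerate}
\item For each $A\subset Q$ there is $d\in Q$ such that at most one $B\in X\cup Y$ satisfies $A\sd B\subset\up d$. This remains true in every ccc extension, for new sets $A$ as well.
\item For each function $r:X\cup Y\to Q$ there are $x\in X$ and $y\in Y$ such that $x\sd y\subset\up r(x)\cup\up r(y)$.
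\end{enumerate}
\end{theorem}

To state the second theorem, fix a partition $\w=\bigcup_{n\in\w}I_n$ into infinite sets, and let $n(t)$ be the index with $t\in I_{n(t)}$. The box-product of Cantor sets $\square_{n\in\w}2^{I_n}$ has the underlying set $2^\w$. For $f\in\w^\w$ put
$$R_f=\{t\in\w:t<f(n(t))\}.$$
Each set $R_f\cap I_n$ is finite, and the sets $\{z':z'|R_f=z|R_f\}$, $f\in\w^\w$, form a neighborhood base at a point $z$. We write $z\equiv_f z'$ if $z(t)=z'(t)$ for all but finitely many $t\in R_f$. The ground model is denoted by $V$.

\begin{theorem}\label{embedding}
There is a ccc poset $\IP$ of size $2^\lambda$ such that every $\IP$-generic extension $V[G]$ contains a map $e:\PP(Q)^V\to2^\w$ and functions $g_d\in\w^\w$, $d\in Q$, with the following properties.
\begin{enumerate}
\item If $e(A)\equiv_{g_d}e(B)$, then $A\sd B\subset\up d$.
\item For every function $F:\PP(Q)^V\to\w^\w$ in $V[G]$ there is a function $r:\PP(Q)^V\to Q$ in $V$ such that
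$$A\sd B\subset\up r(A)\cup\up r(B)\quad\mbox{implies}\quad e(A)\equiv_{\min\{F(A),F(B)\}}e(B).$$
\item For every $f\in\w^\w$ there is $c\in Q$ such that $f\le^*g_d$ for all $d\ge c$.
\end{enumerate}
\end{theorem}

The promises in our forcing conditions go back to Hechler's construction of cofinal subsets of $\w^\w$ of a prescribed order type \cite{He}. Playing two different cofinalities against each other is a familiar source of non-normality; see \cite{Va}. Unlike Hechler's forcing, the poset $\IP$ is not built as an iteration: it adds all the points $e(A)$ and all the functions $g_d$ simultaneously. The usual complete embeddings are replaced by Lemmas~\ref{lifting} and~\ref{reflection}. The second of these uses an isomorphism-of-names argument.

Theorems~\ref{chains}, \ref{embedding} and \ref{main} are proved in Sections~\ref{pchains}, \ref{pembedding} and \ref{pmain}, respectively. Section~\ref{groups} returns to uniform direct limits. For standard facts about forcing we refer to \cite{Ku2}.

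\section{Proof of Theorem~\ref{chains}}\label{pchains}

A {\em chain} is a linearly ordered, and hence well-ordered, subset of $Q$. No chain $C$ is cofinal in $Q$. Otherwise choose $a_i\in C\cap\up(i,0)$ for all $i<\kappa$, and let $\beta<\lambda$ bound the second coordinates of the $a_i$. An element of $C\cap\up(0,\beta+1)$ lies below no $a_i$, so it lies above all of them, which is impossible.

For a bounded chain $Z$ write its order type as $\kappa\cdot\eta+\nu(Z)$ with $\nu(Z)<\kappa$, and put
$$\varphi(Z)=\max\big\{\nu(Z),\,\sup\{i:(i,\beta)\in Z\}\big\}+1<\kappa.$$
Call a chain $C$ {\em admissible} if the first coordinate of each $c\in C$ is at most $\varphi(\{b\in C:b<c\})$.

Let $X$ be the family of admissible chains with unbounded first coordinates, and $Y$ the family of admissible chains with unbounded second coordinates. A chain in $X\cap Y$ would be cofinal, so $X\cap Y=\emptyset$.

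\begin{lemma}\label{discrete}
For each $A\subset Q$ there is $d\in Q$ such that at most one unbounded admissible chain $B$ satisfies $A\sd B\subset\up d$.
\end{lemma}

\begin{proof}
If $A$ contains two incomparable elements, take $d$ strictly above both. Then no chain $B$ satisfies $A\sd B\subset\up d$.

If $A$ is a bounded chain, take $d$ strictly above all elements of $A$, with first coordinate greater than $\varphi(A)$. Let $B$ be an unbounded chain with $A\sd B\subset\up d$. Then $A\subset B$, and the least element of $B\setminus A$ belongs to $\up d$ and has $A$ as its set of predecessors in $B$. So $B$ is not admissible.

If $A$ is an unbounded chain, take $d$ with $A\cap\up d=\emptyset$. Let $B$ be a chain with $A\sd B\subset\up d$. Then $A\subset B$. An element of $B\setminus A$ belongs to $\up d$, so it lies below no element of $A$, and hence it is an upper bound of $A$. Therefore $B=A$.
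\end{proof}

Lemma~\ref{discrete} holds in every ccc extension, and the members of $X\cup Y$ remain unbounded admissible chains there. This proves statement (1).

For statement (2), fix a function $r:X\cup Y\to Q$.

\begin{lemma}\label{node}
Let $Z$ be an admissible chain with the largest element $(i,\beta)$. There are a bounded set $E\subset(\beta,\lambda)$ and an element $s\in Q$ such that the chain $Z^*=Z\cup(\{i\}\times E)$ has the following properties:
\begin{enumerate}
\item[(a)] the first coordinate of $s$ is at most $\nu(Z^*)$;
\item[(b)] for every $\gamma<\lambda$ there is $y\in Y$ with $r(y)=s$, $Z^*\subset y$ and $y\setminus Z^*\subset\{i\}\times(\gamma,\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $Z\cup(\{i\}\times E)$ is an admissible chain for every $E\subset(\beta,\lambda)$. Suppose that the lemma fails. We shall construct an increasing sequence $(\beta_\xi)_{\xi<\lambda}$ in $(\beta,\lambda)$. Put $Z_\xi=Z\cup\{(i,\beta_\eta):\eta<\xi\}$.

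The ordinal $\nu(Z_\xi)$ depends only on $Z$ and $\xi$, and it takes each value $j<\kappa$ for $\lambda$ many $\xi$. So we can fix in advance an enumeration $Q=\{s_\xi:\xi<\lambda\}$, possibly with repetitions, in which the first coordinate of $s_\xi$ is at most $\nu(Z_\xi)$.

At stage $\xi$ the pair $(Z_\xi,s_\xi)$ satisfies (a). So it violates (b) for some $\gamma_\xi<\lambda$. Choose $\beta_\xi$ greater than $\beta$, $\gamma_\xi$ and all $\beta_\eta$, $\eta<\xi$.

The chain $y=\bigcup_{\xi<\lambda}Z_\xi$ belongs to $Y$, and $r(y)=s_\xi$ for some $\xi$. But $Z_\xi\subset y$ and $y\setminus Z_\xi\subset\{i\}\times(\gamma_\xi,\lambda)$, contrary to the choice of $\gamma_\xi$.
\end{proof}

By recursion on $\alpha<\kappa$ we define bounded admissible chains $C_\alpha$, each an end-extension of the previous ones, and elements $c_\alpha,s_\alpha\in Q$. At stage $\alpha$ the union $C_{<\alpha}=\bigcup_{\eta<\alpha}C_\eta$ is a bounded admissible chain. Put $c_\alpha=(i_\alpha,\beta_\alpha)$, where $i_\alpha=\varphi(C_{<\alpha})$ and $\beta_\alpha$ exceeds the second coordinates of all elements of $C_{<\alpha}\cup\{s_\eta:\eta<\alpha\}$. Apply Lemma~\ref{node} to the admissible chain $C_{<\alpha}\cup\{c_\alpha\}$, and let $C_\alpha$ and $s_\alpha$ be the resulting chain and element.

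The sequence $(i_\alpha)_{\alpha<\kappa}$ is strictly increasing, so $x=\bigcup_{\alpha<\kappa}C_\alpha$ belongs to $X$. By (a) and the definition of $\varphi$ we have $c_{\alpha+1}\ge s_\alpha$. Hence
$$x\setminus C_\alpha\subset\up c_{\alpha+1}\subset\up s_\alpha\quad\mbox{for all $\alpha<\kappa$.}$$
Write $r(x)=(j,\gamma)$ and choose $\alpha$ with $i_\alpha\ge j$. By (b), there is $y\in Y$ with $r(y)=s_\alpha$, $C_\alpha\subset y$ and $y\setminus C_\alpha\subset\{i_\alpha\}\times(\gamma,\lambda)\subset\up r(x)$. Then
$$x\sd y\subset(y\setminus C_\alpha)\cup(x\setminus C_\alpha)\subset\up r(x)\cup\up r(y),$$
which completes the proof of Theorem~\ref{chains}.

\section{Proof of Theorem~\ref{embedding}}\label{pembedding}

We call the elements of $Q$ {\em cells} and the elements of $\IU=\PP(Q)\times\w_1$ {\em points}, and we regard $Q$ and $\IU$ as disjoint. For a point $u=(A,\iota)$ put $A_u=A$. The index $\iota$ serves only to provide spare copies of $A$.

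For $u,v\in\IU$ let $m(u,v)$ be the set of minimal elements of $A_u\sd A_v$. This set is finite, and each element of $A_u\sd A_v$ lies above one of its members.

A set $\Lambda\subset Q$ is {\em lower} if $\dn c\subset\Lambda$ for all $c\in\Lambda$. For example, $Q_c=\{b\in Q:b<c\}$ is a lower set. We define a poset $\IP_\Lambda$ for every lower set $\Lambda$. The definition refers only to the posets $\IP_{Q_c}$ with $c\in\Lambda$. So it first defines all $\IP_{Q_c}$ by well-founded recursion on $c$, and then applies to an arbitrary $\Lambda$.

\begin{definition}\label{forcing}
A {\em $c$-task} is a sequence $W=(W_n)_{n\in\w}$ of countable predense subsets of $\IP_{Q_c}$. A condition $p\in\IP_\Lambda$ consists of
\begin{itemize}
\item a {\em length} $\ell_p\in\w$, a finite set $D_p\subset\IU\cup\Lambda$, and a function $h_p:D_p\times\ell_p\to2$;
\item a finite set $T_p$ of {\em ties} $(u,v,N)$, where $u,v\in D_p\cap\IU$ and $N\in\w$;
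\item a finite set $\Pi_p$ of {\em promises} $(c,W,N)$, where $c\in D_p\cap\Lambda$, $W$ is a $c$-task, and $N\in\w$.
\end{itemize}
For two such collections of data we write $q\ext p$, and say that $q$ {\em extends} $p$, if $\ell_p\le\ell_q$, $D_p\subset D_q$, $h_p\subset h_q$, $T_p\subset T_q$ and $\Pi_p\subset\Pi_q$. This is the order of $\IP_\Lambda$, extensions being stronger. A condition must satisfy the following for all $t<\ell_p$.
\begin{enumerate}
\item[(T)] If $(u,v,N)\in T_p$, $t\ge N$ and $h_p(u,t)\ne h_p(v,t)$, then $h_p(c,t)=1$ for some $c\in m(u,v)\cap D_p$.
\item[(P)] If $(c,W,N)\in\Pi_p$, $t\ge N$ and $h_p(c,t)=1$, then $p\ext a$ for some $a\in W_{n(t)}$ with $\ell_a\le t$.
\end{enumerate}
Finally, put $\IP=\IP_Q$.
\end{definition}

Think of $h_p(c,t)=1$ as saying that the cell $c$ is open at time $t$. Tied points may differ only when a cell of $m(u,v)$ is open. A promise allows $c$ to be opened at a time $t\in I_n$ only after the $n$-th part of the task has been done.

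Observe that $\IP_\Lambda=\{p\in\IP:D_p\cap Q\subset\Lambda\}$. Predensity in $\IP_\Lambda$ always refers to common extensions lying in $\IP_\Lambda$. We shall not assume that conditions of $\IP_\Lambda$ which are compatible in $\IP$ are compatible in $\IP_\Lambda$.

The following operations turn a condition $p$ into a condition:
\begin{itemize}
\item adding finitely many points or cells to $D_p$, with all new values equal to $0$;
\item increasing the length, with all new values equal to $0$;
\item adding a tie or a promise with $N=\ell_p$, for members of $D_p$.
\end{itemize}
We call them {\em trivial extensions}.

\begin{lemma}\label{ccc}
The poset $\IP$ is ccc and has size $2^\lambda$.
\end{lemma}

\begin{proof}
By the $\Delta$-system lemma, any uncountable set of conditions contains distinct $p,q$ of the same length such that $h_p$ and $h_q$ agree on their common domain. Take the unions of the corresponding data of $p$ and $q$. Each tie or promise of the union satisfies (T) or (P) because it does so in $p$ or in $q$. So the union is a common extension.

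Since $(2^\lambda)^\w=2^\lambda$, induction on $c$ shows that there are at most $2^\lambda$ many $c$-tasks. Hence $|\IP|=|\IU|=2^\lambda$.
\end{proof}

The next lemma says that a predense subset of $\IP_\Lambda$ can be met without opening cells outside $\Lambda$.

\begin{lemma}\label{lifting}
Let $\Lambda$ be a lower set, $B$ a predense subset of $\IP_\Lambda$, and $p\in\IP$. There is $q\in\IP$ extending both $p$ and some member of $B$ such that
\begin{enumerate}
\item[(i)] $h_q(c,t)=0$ whenever $c\in(D_p\cap Q)\setminus\Lambda$ and $\ell_p\le t<\ell_q$;
\item[(ii)] all cells in $D_q\setminus D_p$, and the cells of all promises in $\Pi_q\setminus\Pi_p$, belong to $\Lambda$.
\end{enumerate}
In particular, $B$ is predense in $\IP_{\Lambda'}$ for every lower set $\Lambda'\supset\Lambda$.
\end{lemma}

\begin{proof}
Put $\ell=\ell_p$. Define $p^-$ to have length $\ell$, the set $D_{p^-}=D_p\cap(\IU\cup\Lambda)$, and the corresponding restriction of $h_p$. Its ties are the triples $(u,v,\ell)$ for $(u,v,N)\in T_p$. Its promises are the triples $(c,W,\ell)$ for $(c,W,N)\in\Pi_p$ with $c\in\Lambda$. Conditions (T) and (P) hold vacuously, so $p^-\in\IP_\Lambda$.

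Choose $s\in\IP_\Lambda$ extending $p^-$ and a member of $B$. Put
$$\ell_q=\ell_s,\quad D_q=D_p\cup D_s,\quad T_q=T_p\cup T_s,\quad\Pi_q=\Pi_p\cup\Pi_s.$$
The functions $h_p$ and $h_s$ agree on their common domain. Extend $h_p\cup h_s$ by zeros to get $h_q$.

The ties and promises of $s$ are respected in $q$, because they are respected in $s$. Those of $p$ are respected at times $t<\ell$, because $p$ is a condition. At times $t\ge\ell$, a tie of $p$ is respected because its copy is respected in $s$, and the same applies to a promise of $p$ for a cell in $\Lambda$. A promise of $p$ for a cell $c\notin\Lambda$ is respected at these times because $h_q(c,t)=0$. So $q$ is a condition, and (i) and (ii) are clear.
\end{proof}

Define the {\em support} of a condition by recursion:
$$\supp p=(D_p\cap\IU)\cup\bigcup\big\{\supp a:(c,W,N)\in\Pi_p,\ a\in\textstyle\bigcup_{n\in\w}W_n\big\}.$$
It is a countable set of points.

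Let $\Lambda$ be a lower set, and let $\pi$ be a permutation of $\IU$ such that $A_{\pi u}\cap\Lambda=A_u\cap\Lambda$ for all $u$. Then $\pi$ induces an automorphism of $\IP_\Lambda$. It renames the points in $D_p$, $h_p$ and $T_p$, and replaces each promise $(c,(W_n)_{n\in\w},N)$ by $(c,(\pi[W_n])_{n\in\w},N)$. Indeed, by induction on $c\in\Lambda$, the permutation $\pi$ induces an automorphism of $\IP_{Q_c}$ and therefore maps $c$-tasks to $c$-tasks. Condition (P) is then preserved. Condition (T) is preserved because $m(u,v)\cap\Lambda$ is the set of minimal elements of $(A_u\sd A_v)\cap\Lambda$. The same induction shows that $\supp\pi p=\pi[\supp p]$, and that $\pi p=p$ if $\pi$ fixes $\supp p$ pointwise.

The following converse of Lemma~\ref{lifting} is the main step of the proof.

\begin{lemma}\label{reflection}
For every countable predense set $B\subset\IP$ there is $r\in Q$ such that $B$ is a predense subset of $\IP_{\dn r}$.
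\end{lemma}

\begin{proof}
Let $S=\bigcup_{b\in B}\supp b$. Choose $r$ so that $\Lambda=\dn r$ contains all the sets $D_b\cap Q$, $b\in B$, and all the sets $m(u,v)$, $u,v\in S$. Then $B\subset\IP_\Lambda$.

For $A\subset Q$ define $A^*\subset Q$ as follows. Put $A^*\cap\Lambda=A\cap\Lambda$. A cell $c\notin\Lambda$ belongs to $A^*$ if and only if there is $v\in S$ with
$$c\in A_v\quad\mbox{and}\quad A_v\cap\Lambda\cap\dn c=A\cap\Lambda\cap\dn c.$$
This operation has two properties.

First, $A_u^*=A_u$ for $u\in S$. The inclusion $A_u\subset A_u^*$ is clear. If $c\in A_u^*\setminus A_u$ is witnessed by $v\in S$, then $c\in A_u\sd A_v$. So some element of $m(u,v)\subset\Lambda$ lies below $c$, which contradicts $A_v\cap\Lambda\cap\dn c=A_u\cap\Lambda\cap\dn c$.

Second, for any $A_1,A_2\subset Q$ all minimal elements of $A_1^*\sd A_2^*$ lie in $\Lambda$. Indeed, if $c\in(A_1^*\sd A_2^*)\setminus\Lambda$, then $A_1$ and $A_2$ differ on $\Lambda\cap\dn c$, and so $c$ is not minimal.

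Now let $a\in\IP_\Lambda$. For the points $u\in(\supp a)\setminus S$ choose pairwise distinct points $u'=(A_u^*,\iota_u)$ outside the countable set $S\cup\supp a$. Let $\pi$ interchange each such $u$ with $u'$ and fix all other points. Then $\pi$ induces an automorphism of $\IP_\Lambda$ which fixes every member of $B$. Put $S'=S\cup\supp\pi a$. For each $v\in S'$ the set $A_v$ has the form $A^*$. Therefore
\begin{equation}\label{low}
m(v,w)\subset\Lambda\quad\mbox{for all }v,w\in S'.
\end{equation}

Since $B$ is predense in $\IP$, some $q\in\IP$ extends $\pi a$ and a condition $b\in B$. We define a restriction $q'$ of $q$. It has the same length, $D_{q'}=D_q\cap(S'\cup\Lambda)$, and $h_{q'}$ is the restriction of $h_q$. Keep the ties of $q$ between points of $S'$. Keep those promises $(c,W,N)$ of $q$ for which $c\in\Lambda$ and all members of $\bigcup_nW_n$ have support in $S'$. By the definitions of $q'$ and of the support,
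\begin{equation}\label{restrict}
\mbox{if $s\in\IP_\Lambda$, $\supp s\subset S'$ and $q\ext s$, then $q'\ext s$.}
\end{equation}
Condition (T) for $q'$ follows from (\ref{low}), and condition (P) follows from (\ref{restrict}). So $q'\in\IP_\Lambda$. By (\ref{restrict}) again, $q'$ extends $\pi a$ and $b$. Consequently, $\pi^{-1}q'\in\IP_\Lambda$ extends $a$ and $\pi^{-1}b=b$.
\end{proof}

It remains to see that the promises leave enough freedom to open a given cell.

\begin{lemma}\label{opening}
For any $p\in\IP$, $c\in Q$ and $n\in\w$ there are $q\ext p$ and $t\in I_n$ with $\ell_p\le t<\ell_q$ such that
\begin{enumerate}
\item[(i)] $c\in D_q$ and $h_q(c,t)=1$;
\item[(ii)] for $u\in D_q\cap\IU$ we have $h_q(u,t)=1$ if and only if $c\in A_u$;
\item[(iii)] $h_q(d,t')=0$ whenever $d\in D_p\cap Q$, $d\not\le c$ and $\ell_p\le t'\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a promise $(b,W,N)$ of a condition {\em pending} if $b\le c$ and the condition extends no member of $W_n$. If there is a pending promise $(b,W,N)$, extend the condition by applying Lemma~\ref{lifting} to $\Lambda=Q_b$ and $B=W_n$. This promise is then not pending in any further extension. The finitely many promises added at this step are for cells strictly below $b$.

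Starting from $p$, repeat this step as long as possible. The process stops. Otherwise, regard the promises added at a step as children of the promise treated at that step. We get an infinite finitely branching forest with finitely many roots, and K\"onig's lemma gives an infinite decreasing sequence in $Q$.

So we obtain $p_1\ext p$ with no pending promises. By Lemma~\ref{lifting}(i), no cell $d\in D_p$ with $d\not\le c$ is opened at a time $\ge\ell_p$. By trivial extensions which add no ties or promises, we may arrange that $D_{p_1}$ contains $c$ and the sets $m(u,v)$ for all $(u,v,N)\in T_{p_1}$, and that $t=\ell_{p_1}$ belongs to $I_n$.

Let $q$ be obtained from $p_1$ by increasing the length by one. For a point $u$ put $h_q(u,t)=1$ if and only if $c\in A_u$. For a cell $b$ put $h_q(b,t)=1$ if and only if $b\le c$. If tied points $u,v$ differ at time $t$, then $c\in A_u\sd A_v$, so some $b\in m(u,v)$ satisfies $b\le c$. Thus (T) holds. Condition (P) holds because $p_1$ has no pending promises and has length $t$. Properties (i)--(iii) are clear.
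\end{proof}

Now let $G\subset\IP$ be generic over $V$. In view of the trivial extensions, $h=\bigcup_{p\in G}h_p$ is defined on all of $(\IU\cup Q)\times\w$. For $A\in\PP(Q)^V$ and $d\in Q$ put
$$e(A)(t)=h\big((A,0),t\big)\quad\mbox{and}\quad g_d(n)=\min\{t\in I_n:h(d,t)=1\}.$$
By Lemma~\ref{opening}(i), the number $g_d(n)$ is defined for every $n$. We verify the three statements of Theorem~\ref{embedding}.

\smallskip
{\em Statement} (1). Suppose that $c\in A\sd B$ and $d\not\le c$. Let $p$ be any condition with $(A,0),(B,0),d\in D_p$. Choose $n$ so that $I_n$ contains no number less than $\ell_p$, and take $q$ and $t$ from Lemma~\ref{opening}. By (ii), $q$ forces $e(A)(t)\ne e(B)(t)$. By (iii), it forces $g_d(n)>t$, that is, $t\in R_{g_d}$. Since $t\ge\ell_p$ and $\ell_p$ can be arbitrarily large, genericity gives $e(A)\not\equiv_{g_d}e(B)$.

\smallskip
Before treating (2) and (3), we assign in $V$ a cell $\rho(\dot f)$ to each name $\dot f$ for an element of $\w^\w$. For every $n$, the conditions $a$ which force $\dot f(n)\le\ell_a$ are dense in $\IP$. Let $W_n$ be a maximal antichain of $\IP$ consisting of such conditions. By Lemmas~\ref{ccc} and \ref{reflection}, $W_n$ is a countable predense subset of $\IP_{\dn r_n}$ for some $r_n\in Q$. Choose $\rho(\dot f)$ strictly above all $r_n$. By Lemma~\ref{lifting}, the sequence $W=(W_n)_{n\in\w}$ is a $c$-task for every $c\ge\rho(\dot f)$.

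Let $f$ be the value of $\dot f$ in $V[G]$. We claim that for every $c\ge\rho(\dot f)$
\begin{equation}\label{bound}
\mbox{the set $\{t\in R_f:h(c,t)=1\}$ is finite.}
\end{equation}
Indeed, by density some condition in $G$ contains a promise $(c,W,N)$. If $t\ge N$ and $h(c,t)=1$, then (P) yields $a\in W_{n(t)}\cap G$ with $\ell_a\le t$. Hence $f(n(t))\le\ell_a\le t$, and so $t\notin R_f$.

\smallskip
{\em Statement} (3). By (\ref{bound}), for $d\ge\rho(\dot f)$ and all but finitely many $n$ we have $g_d(n)\notin R_f$. As $g_d(n)\in I_n$, this means that $f(n)\le g_d(n)$.

\smallskip
{\em Statement} (2). Using a name for $F$, choose in $V$ a family of names $\dot f_A$ for elements of $\w^\w$ whose values in $V[G]$ are the functions $F(A)$. Put $r(A)=\rho(\dot f_A)$. Then $r\in V$.

Suppose that $A\sd B\subset\up r(A)\cup\up r(B)$, and put $u=(A,0)$ and $v=(B,0)$. By (\ref{bound}), each of the finitely many cells $c\in m(u,v)$ is open at only finitely many times in
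$$R_{F(A)}\cap R_{F(B)}=R_{\min\{F(A),F(B)\}}.$$
By density, some condition in $G$ contains a tie $(u,v,N)$. So by (T), the functions $e(A)$ and $e(B)$ differ at only finitely many times in this set. The proof of Theorem~\ref{embedding} is complete.

\section{Proof of Theorem~\ref{main}}\label{pmain}

Let $X,Y\in V$ be the families from Theorem~\ref{chains}. We work in the extension $V[G]$ from Theorem~\ref{embedding}. For a point $z$ of $\square_{n\in\w}2^{I_n}$ let $[z]$ be the set of points $z'$ with $z'|I_n=z|I_n$ for all but finitely many $n$. For $f\in\w^\w$ put $N_f(z)=\{z':z'\equiv_fz\}$. This set is open, and it is a union of classes $[z']$.

The following lemma is due to Kunen \cite{Ku}. We include the short proof.

\begin{lemma}\label{tube}
Every open set $O\supset[z]$ contains $N_f(z)$ for some $f\in\w^\w$.
\end{lemma}

\begin{proof}
For each $k$ the set $Z_k=\{z':z'|I_n=z|I_n\mbox{ for all }n\ge k\}$ is a compact subset of $O$. Cover it by finitely many basic neighborhoods of its points which lie in $O$, and let $f_k$ be the maximum of the functions determining them. Then $O$ contains every $z'$ that agrees with $z$ on $R_{f_k}\cap I_n$ for all $n\ge k$. The function $f(n)=\max_{k\le n}f_k(n)$ is as required.
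\end{proof}

Put $\tilde X=\bigcup_{x\in X}[e(x)]$ and $\tilde Y=\bigcup_{y\in Y}[e(y)]$. The next two lemmas show that $\square_{n\in\w}2^{I_n}$ is not normal.

\begin{lemma}\label{closures}
The sets $\tilde X$ and $\tilde Y$ have disjoint closures.
\end{lemma}

\begin{proof}
Suppose that $z$ belongs to both closures. Then for each $f\in\w^\w$ the family
$$\mathcal A_f=\{B\in X\cup Y:e(B)\equiv_fz\}$$
meets both $X$ and $Y$. By Theorem~\ref{embedding}(1), for each $d\in Q$ the set $A_d=B\setminus\up d$ is the same for all $B\in\mathcal A_{g_d}$.

For $d,d'\in Q$ the intersection $\mathcal A_{g_d}\cap\mathcal A_{g_{d'}}=\mathcal A_{\max\{g_d,g_{d'}\}}$ is not empty. So $A_d$ and $A_{d'}$ agree outside $\up d\cup\up d'$. It follows that the set $A=\bigcup_{d\in Q}A_d$ satisfies $A\setminus\up d=A_d$ for all $d$.

Thus for every $d\in Q$ the inclusion $A\sd B\subset\up d$ holds for all $B\in\mathcal A_{g_d}$, and so for at least two members of $X\cup Y$. This contradicts Theorem~\ref{chains}(1).
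\end{proof}

\begin{lemma}\label{meet}
Any two open sets $O_X\supset\tilde X$ and $O_Y\supset\tilde Y$ intersect.
\end{lemma}

\begin{proof}
By Lemma~\ref{tube}, there is a function $F:\PP(Q)^V\to\w^\w$ such that $N_{F(x)}(e(x))\subset O_X$ for all $x\in X$ and $N_{F(y)}(e(y))\subset O_Y$ for all $y\in Y$. Let $r\in V$ be the function given by Theorem~\ref{embedding}(2).

Applying Theorem~\ref{chains}(2) in $V$, find $x\in X$ and $y\in Y$ with $x\sd y\subset\up r(x)\cup\up r(y)$. Then $e(x)$ and $e(y)$ agree at all but finitely many elements of $R_{F(x)}\cap R_{F(y)}$.

Let $z$ coincide with $e(x)$ on $R_{F(x)}$ and with $e(y)$ elsewhere. Then $z\equiv_{F(x)}e(x)$ and $z\equiv_{F(y)}e(y)$. So $z\in O_X\cap O_Y$.
\end{proof}

It remains to compute the cardinal invariants. Theorem~\ref{embedding}(3) gives $\dd\le\lambda$. It also gives $\bb\ge\kappa$, since subsets of $Q$ of size $<\kappa$ are bounded.

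For the reverse inequalities we show that for each $f\in\w^\w$ the set $\{d\in Q:g_d\le^*f\}$ is bounded in $Q$. Apply Theorem~\ref{embedding}(2) to the constant function $F$ with value $f$, and put $c=r(\emptyset)$. Then $e(\{c\})\equiv_fe(\emptyset)$. If $g_d\le^*f$, then $e(\{c\})\equiv_{g_d}e(\emptyset)$, and Theorem~\ref{embedding}(1) gives $d\le c$.

Consequently, the family $\{g_{(i,0)}:i<\kappa\}$ is unbounded, and fewer than $\lambda$ functions cannot dominate the family $\{g_{(0,\beta)}:\beta<\lambda\}$. So $\bb=\kappa$ and $\dd=\lambda$.

Finally, $e$ is injective by Theorem~\ref{embedding}(1), so $\cc\ge\mu$. Since $\IP$ is ccc and has size $\mu$, and $\mu^\w=\mu$ in $V$, we also have $\cc\le\mu$. Theorem~\ref{main} is proved.

\section{Box-products and uniform direct limits of groups}\label{groups}

For a sequence of Hausdorff topological groups $(H_n)_{n\in\w}$, the small box-product $\cbox_{n\in\w}H_n$ is a closed normal subgroup of $\square_{n\in\w}H_n$. By \cite[5.5]{BR}, it carries the topology of the uniform direct limit of the finite products. For metrizable groups this subgroup is paracompact. In our model the failure of normality persists after it is factored out.

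\begin{proposition}\label{quotient}
In the model of Theorem~\ref{main}, for every sequence $(H_n)_{n\in\w}$ of non-discrete completely metrizable groups, neither $\square_{n\in\w}H_n$ nor the quotient group $\square_{n\in\w}H_n/\cbox_{n\in\w}H_n$ is normal.
\end{proposition}

\begin{proof}
Each $H_n$ is completely metrizable and has no isolated points, so it contains a Cantor set $C_n$. Identify $C_n$ with $2^{I_n}$, so that $\tilde X,\tilde Y\subset\square_{n\in\w}C_n$. Let $\hat X$ and $\hat Y$ be the unions of the cosets of $\cbox_{n\in\w}H_n$ that meet $\tilde X$ and $\tilde Y$, respectively. Their closures in $\square_{n\in\w}H_n$ are also unions of cosets.

Suppose that $z=(z_n)_{n\in\w}$ belongs to both closures. Since the sets $C_n$ are closed, $z_n\in C_n$ for all but finitely many $n$. Changing finitely many coordinates, we may assume that $z\in\square_{n\in\w}C_n$. Any open box around $z$ contains a point of $\hat X$. Replacing finitely many coordinates of this point by those of $z$, we get a point of $\tilde X$ in the same box. The same applies to $\tilde Y$, which contradicts Lemma~\ref{closures}.

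So the closures of $\hat X$ and $\hat Y$ are disjoint. By Lemma~\ref{meet}, they cannot be separated by open sets. Their images in the quotient group are therefore disjoint closed sets which cannot be separated either.
\end{proof}

In particular, it is consistent that the quotient of $\square^\w\IR$ by the LF-space $\IR^\infty$ is not normal.

\begin{remark}\label{sequence}
The box-product problem is often also posed for the convergent sequence $\w+1$; see \cite{RW}. Our construction uses a Cantor set in each coordinate and does not apply to countable factors. We do not know whether $\square^\w(\w+1)$ is normal in the model of Theorem~\ref{main}, or whether it is normal in ZFC.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BMSY} T.~Banakh, K.~Mine, K.~Sakai, T.~Yagasaki, {\em Homeomorphism and diffeomorphism groups of non-compact manifolds with the Whitney topology}, Topology Proc. {\bf 37} (2011), 61--93; arXiv:0802.0337.

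\bibitem{BR} T.~Banakh, D.~Repov\v s, {\em The topological structure of direct limits in the category of uniform spaces}, Topology Appl. {\bf 157} (2010), 1091--1100.

\bibitem{vD1} E.\,K.~van Douwen, {\em The box product of countably many metrizable spaces need not be normal}, Fund. Math. {\bf 88} (1975), 127--132.

\bibitem{vD2} E.\,K.~van Douwen, {\em Covering and separation properties of box products}, in: Surveys in General Topology, Academic Press, 1980, 55--129.

\bibitem{He} S.\,H.~Hechler, {\em On the existence of certain cofinal subsets of ${}^\w\w$}, in: Axiomatic Set Theory, Proc. Sympos. Pure Math. {\bf 13}, Part II, Amer. Math. Soc., 1974, 155--173.

\bibitem{Ku} K.~Kunen, {\em Paracompactness of box products of compact spaces}, Trans. Amer. Math. Soc. {\bf 240} (1978), 307--316.

\bibitem{Ku2} K.~Kunen, {\em Set Theory. An Introduction to Independence Proofs}, North-Holland, 1980.

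\bibitem{La} L.\,B.~Lawrence, {\em Failure of normality in the box product of uncountably many real lines}, Trans. Amer. Math. Soc. {\bf 348} (1996), 187--203.

\bibitem{Ro1} J.~Roitman, {\em More paracompact box products}, Proc. Amer. Math. Soc. {\bf 74} (1979), 171--176.

\bibitem{Ro2} J.~Roitman, {\em Paracompact box products in forcing extensions}, Fund. Math. {\bf 102} (1979), 219--228.

\bibitem{RW} J.~Roitman, S.~Williams, {\em Paracompactness, normality, and related properties of topologies on infinite products}, Topology Appl. {\bf 195} (2015), 79--92.

\bibitem{Ru} M.\,E.~Rudin, {\em The box product of countably many compact metric spaces}, General Topology Appl. {\bf 2} (1972), 293--298.

\bibitem{Va} J.\,E.~Vaughan, {\em Non-normal products of $\w_\mu$-metrizable spaces}, Proc. Amer. Math. Soc. {\bf 51} (1975), 203--208.

\bibitem{Wi} S.\,W.~Williams, {\em Box products}, in: Handbook of Set-Theoretic Topology, North-Holland, 1984, 169--200.

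\end{thebibliography}

\end{document}
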